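\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\im}{\mathrm i}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Reducibility of the Schr\"odinger equation in the disk and on
surfaces of revolution with time quasiperiodic potentials}
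\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Schr\"odinger equation in the disk with Dirichlet
boundary conditions. The potential is the sum of an arbitrary smooth
static part and a small smooth part which is quasiperiodic in time with
$n$ frequencies; no symmetry is assumed. We show that the equation is
reducible for all frequencies in a Diophantine class, except for a set
of Hausdorff dimension at most $n-1$. The same holds on nonspherical
ellipsoids of revolution and on almost every convex surface of
revolution.
\end{abstract}

\section{Introduction}

This paper deals with the reducibility problem for the equation
\begin{equation}\label{schro}
\im\dot\psi=\big(-\Delta+V(x)+\epsilon W(\omega t,x)\big)\psi\ ,
\qquad x\in\cM\ ,
\end{equation}
where $V$ and $W$ are real smooth functions and $\omega\in\R^n$. Here
$\cM$ is either the closed unit disk, with the condition
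$\psi|_{\partial\cM}=0$, or a surface of revolution satisfying a weak
twist condition. We show that, for $\epsilon$ small and for almost
every $\omega$ in a given Diophantine class, a unitary quasiperiodic
change of variables makes \eqref{schro} autonomous. It follows that the
Floquet spectrum is pure point and that all the Sobolev norms of smooth
solutions stay bounded. A basic example is a particle in a circular box
driven by a weak electric field, $W=E(\omega t)\cdot x$.

In one space dimension reducibility is known in great generality, even
for unbounded perturbations (see \cite{BG01,Bam17}). In higher dimension
it has been proved on the square torus \cite{EK09}, for the harmonic
oscillator \cite{GP19}, for central functions on groups of rank one
\cite{CHP15}, and on spheres and Zoll manifolds \cite{FG19,FGN20}. In
all these cases the unperturbed eigenvalues lie in an arithmetic
progression, or in clusters separated by growing gaps, and this is what
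allows one to impose the second Melnikov conditions. The squares of the
Bessel zeros have no such structure. To our knowledge no reducibility
theorem was available for nonradial potentials in the disk, nor for
general potentials on a convex surface of revolution which is not Zoll.

The closest results on these spaces are the following. On surfaces of
revolution, Bambusi and Langella \cite{BL22} bound the growth of Sobolev
norms by an arbitrarily small power of time, for perturbations much more
general than ours. In the disk, Dong \cite{Don26} constructs response
solutions with two frequencies for a forced nonlinear Klein--Gordon
equation; he inverts the linearized operator but does not address
stability.

The plan of the proof is to impose no Melnikov condition during the
iteration. A separation property of the eigenvalues, of the kind used by
Bourgain on tori \cite{Bou98}, shows that at each step the resonant
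modes form clusters of polynomial size. We diagonalize these clusters
exactly, and obtain almost reducibility for \emph{every} frequency in
the Diophantine class. Afterwards we prove that, for typical $\omega$,
the limiting eigenvalues have no resonances of high order. This makes
the sequence of conjugations compact. We never use decay of matrix
elements in the radial quantum number, which in the disk is in general
only polynomial because of the boundary.

Several ingredients come from earlier work. Accepting resonances in
order to reach a set of full measure is the method of Eliasson
\cite{Eli92} and Krikorian \cite{Kri99} in finite dimension, and
covariant block diagonalizations appear in \cite{Eli97}. The elimination
of all the nonresonant terms by a fixed point argument is modelled on a
lemma of Hou and You \cite{HY12}. We solve the homological equation by a
weighted integral along the unperturbed flow, as in \cite{Bam17}, with a
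smooth energy filter as in \cite{HW05}. Measure estimates through the
eigenvalues of selfadjoint truncations are used in \cite{BB13}. Finally,
chains of Bessel zeros were first bounded, for the Klein--Gordon small
divisors, in \cite[Sect.~3]{Don26}. Our Lemma \ref{sep} is a different
statement, but its proof has the same two steps: exclusion of the
glancing region and a convexity argument on three points.

\section{Statement of the Main Result}

By a surface of revolution we mean the sphere with a metric
\begin{equation}\label{metric}
h(\cos u)^2du^2+\sin^2u\,d\theta^2\ ,\qquad
h\in C^\infty([-1,1])\ ,\quad h>0\ ,\quad h(\pm1)=1\ .
\end{equation}
Up to scaling, these are the rotationally symmetric spheres on which the
length of the parallels has a single critical point, which is
nondegenerate (see \cite[Prop.~1.3.5]{Zel98}). They include all those
with positive curvature. The action of a unit speed geodesic with angular
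momentum $c\in[-1,1]$ is
\begin{equation}\label{action}
g(c):=|c|+\frac1\pi\int_{\sin u\geq|c|}
\sqrt{1-\frac{c^2}{\sin^2u}}\;h(\cos u)\,du\ ,
\end{equation}
and $g\in C^\infty([-1,1])$ by Lemma \ref{generic}.

\begin{definition}
The surface is \emph{Diophantine} if there are $c_0>0$ and an integer
$\beta\geq0$ such that
\begin{equation}\label{twist}
|g''(c)|+\Big|g'(c)-\frac pq\Big|\geq\frac{c_0}{q^{\beta}}\ ,\qquad
\forall c\in[-1,1]\ ,\quad\forall p,q\in\Z\ ,\ q\geq1\ .
\end{equation}
\end{definition}

\begin{remark}
Conditions of this type were used by Bleher \cite{Ble94}. The twist
condition $g''\neq0$ implies \eqref{twist}, and it holds on every
nonspherical ellipsoid of revolution. Moreover, for \emph{any} $h$, the
surface defined by $h(z)+t(1-z^2)$ is Diophantine for almost every
$t\geq0$. This is the meaning of ``almost every surface'' in the
abstract. Both facts are proved in Lemma \ref{generic}.
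\end{remark}

Put $H_0:=1-\Delta$ and $L:=-\im\partial_\theta$, where in the disk
$\theta$ is the polar angle. We fix an orthonormal basis
$(e_a)_{a\in\cA}$ of $L^2(\cM)$ with
$$
H_0e_a=\lambda_ae_a\ ,\qquad Le_a=m_ae_a\ ,\qquad m_a\in\Z\ ,
$$
and write all matrices in this basis. For $s\geq0$ we set
$\cH^s:=D(H_0^{s/2})$; in the disk $\cH^2=H^2\cap H^1_0$. We fix
$\tau>n-1$ and define
$$
\Omega:=[1,2]^n\ ,\qquad\Omega_\gamma:=\{\omega\in\Omega:\
|\omega\cdot l|\geq\gamma|l|^{-\tau}\ \ \forall l\in\Z^n\setminus\{0\}\}\ .
$$
The measure of $\Omega\setminus\Omega_\gamma$ is $O(\gamma)$.

\begin{theorem}\label{main}
Let $\cM$ be the disk or a Diophantine surface of revolution. Let
$V\in C^\infty(\cM)$ and $W\in C^\infty(\T^n\times\cM)$ be real, and let
$\gamma>0$. There is $\epsilon_*>0$ and, for each
$|\epsilon|<\epsilon_*$, a set $\cE_\epsilon$ of Hausdorff dimension at
most $n-1$, with the following property. For every
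$\omega\in\Omega_\gamma\setminus\cE_\epsilon$ there are unitary
operators $U(\phi)$, $\phi\in\T^n$, and a real diagonal operator
$H_\infty=\diag(\mu_a)$ such that the solutions of \eqref{schro} are
\begin{equation}\label{floquet}
\psi(t)=U(\omega t)\,e^{-\im tH_\infty}\,U(0)^{-1}\psi(0)\ .
\end{equation}
Moreover:
\begin{itemize}
\item[1.] $\sup_a|\mu_a-\lambda_a|<\infty$;
\item[2.] for $0\leq s\leq2$ the operators $U(\phi)^{\pm1}$ are bounded
on $\cH^s$, uniformly in $\phi$;
\item[3.] $U^{\pm1}\in C^\infty(\T^n;B(\cH^s;\cH^{s'}))$ for
$0\leq s'<s\leq2$, and $Ue_a\in C^\infty(\T^n;\cH^2)$ for all $a$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor}
For $\epsilon$ and $\omega$ as in Theorem \ref{main}:
\begin{itemize}
\item[1.] the Floquet operator
$-\im\omega\cdot\partial_\phi-\Delta+V+\epsilon W$ has pure point
spectrum in $L^2(\T^n\times\cM)$;
\item[2.] if $\psi(0)\in\cH^s$, $0\leq s\leq2$, then $\psi$ is almost
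periodic in $\cH^s$ and
$\|\psi(t)\|_{\cH^s}\leq C\|\psi(0)\|_{\cH^s}$;
\item[3.] every solution $\psi\in C^\infty(\R\times\cM)$ satisfies
$\sup_{t\in\R}\|\psi(t)\|_{H^s(\cM)}<\infty$ for all $s$.
\end{itemize}
\end{corollary}

\begin{remark}
The potential $V$ need be neither small nor rotation invariant. The
threshold $\epsilon_*$ depends only on $\cM$, $V$, $W$, $\gamma$ and
$\tau$, and no set of positive measure is removed from $\Omega_\gamma$.
In exchange, as in \cite{Eli92,Kri99}, the bounds on $U$ depend on
$\omega$, and we do not claim that $U$ is close to a constant or regular
in $\omega$.
\end{remark}

\begin{remark}
The proof does not cover balls of dimension three or more, whose
eigenvalues have unbounded multiplicity.
\end{remark}

\section{Proof of Theorem \ref{main}}

Replacing $V$ by $V-1$, we write the Hamiltonian as $H_0+P(\omega t)$,
with $P:=V+\epsilon W$.

\subsection{Some operator calculus}

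For a continuous map $A:\T^n\to B(L^2)$, with Fourier coefficients
$\hat A(l)$, and for $\nu=(l,m)\in\Z^{n+1}$, define the strong integral
$$
A_\nu:=\frac1{(2\pi)^{n+1}}\int_{\T^{n+1}}e^{-\im(l\cdot\phi+m\theta)}\,
e^{\im\theta L}A(\phi)e^{-\im\theta L}\,d\phi\,d\theta\ .
$$
The entries of $A_\nu$ are $\hat A(l)_{ab}$ if $m_a-m_b=m$, and zero
otherwise. Clearly $\|A_\nu\|\leq\sup_\phi\|A(\phi)\|$. If $A$ is the
multiplication by a smooth function, then $\|A_\nu\|$ decays faster than
any power of $|\nu|$. We denote
$\Pi_MA:=\sum_{|\nu|\leq M}A_\nu e^{\im l\cdot\phi}$; this truncation
preserves selfadjointness.

\begin{definition}
For $N\geq1$, $\cB_N$ is the space of the maps $A$ such that
$$
|A|_N:=\sum_{\nu}e^{|\nu|/N}\|A_\nu\|<\infty\ .
$$
We denote by $\cO$ the algebra of the maps of class
$C^\infty(\T^n;B(\cH^s))$ for both $s=0$ and $s=2$, and by
$\|A\|_{(r)}$ the sum of the two corresponding $C^r$ norms.
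\end{definition}

Since $(AB)_\nu=\sum_{\nu'}A_{\nu'}B_{\nu-\nu'}$, the space $\cB_N$ is a
Banach algebra. One has $|A^*|_N=|A|_N$, and $|A|_N$ is nonincreasing in
$N$.

{\it In what follows $D=\diag(d_a)$ is always a real diagonal operator
with $D-H_0$ bounded, and the corresponding calligraphic letter stands
for $\cD:=-\im\omega\cdot\partial_\phi+D$.} We put $D_0:=H_0$, so that
the Floquet operator is $\cK:=\cD_0+P$. The commutator $[\cD,A]$ is
defined by its entries
$$
(\omega\cdot l+d_a-d_b)\,\hat A(l)_{ab}\ .
$$
Suppose that $A$ and $[\cD,A]$ belong to $\cB_N$. Then
$[H_0,A]=[\cD,A]+\im\omega\cdot\partial_\phi A-[D-H_0,A]$ is bounded and
smooth in $\phi$. Hence $A,A^*\in\cO$ and
\begin{equation}\label{reg}
\|A\|_{(r)}+\|A^*\|_{(r)}\leq C_rN^{r+1}\big(|A|_N+|[\cD,A]|_N\big)\ ,
\end{equation}
where $C_r$ depends on $D$ only through a bound for $\|D-H_0\|$. All the
conjugations below belong to $\cO$, and the identities involving $\cD$
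hold on $C^\infty(\T^n;\cH^2)$.

\subsection{Main lemmas}

We state here the three lemmas on which the iteration rests. Their
proofs are in Sect.~\ref{proofs}. Apart from the decay of $V_\nu$ and
$W_\nu$, the geometry of $\cM$ enters only through the Weyl bound
\begin{equation}\label{weyl}
\#\{a:\lambda_a\leq E\}\leq CE
\end{equation}
and through the first lemma.

\begin{definition}
Two indices $a,b\in\cA$ are \emph{$K$-adjacent} if $|m_a-m_b|\leq K$ and
$|\lambda_a-\lambda_b|\leq K$. A subset of $\cA$ is \emph{$K$-connected}
if it is connected for this relation.
\end{definition}

\begin{lemma}\label{sep}
There is an integer $\sigma\geq1$ such that, for every $K\geq2$, every
$K$-connected set has at most $K^\sigma$ elements.
\end{lemma}

The second lemma removes the nonresonant part of a perturbation.

\begin{lemma}\label{normal}
There is an absolute constant $c_1\geq1$ with the following property.
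Let $\kappa>0$, and let $R=R^*\in\cB_N$ satisfy $c_1|R|_N\leq\kappa$.
Then there are $X=-X^*$ and $Z=Z^*$ in $\cB_N$ such that
\begin{gather}
e^{-X}(\cD+R)e^X=\cD+Z\ ,\qquad
\kappa|X|_N+|[\cD,X]|_N+|Z|_N\leq c_1|R|_N\ ,\label{nf}\\
\hat Z(l)_{ab}\neq0\quad\Longrightarrow\quad
|\omega\cdot l+d_a-d_b|\leq\kappa\ .\label{res}
\end{gather}
\end{lemma}

The third one diagonalizes the resonant part.

\begin{lemma}\label{block}
Given $c_2,\gamma>0$, the following holds for all large $M$, with
$M':=M^{2\sigma+1}$. Let $\omega\in\Omega_\gamma$, $\|D-H_0\|\leq c_2$
and $\kappa\leq c_2$. Let $Z=Z^*=\Pi_MZ$ satisfy \eqref{res}. Assume that
either $Z$ is independent of $\phi$, or $\kappa\leq(M')^{-\tau-1}$. Then
there are a unitary valued map $Q=\Pi_{M'}Q\in\cO$ and a diagonal
operator $D'$ such that
\begin{gather}
Q^*(\cD+Z)Q=\cD'\ ,\qquad\|D'-D\|\leq\|Z(0)\|\ ,\label{diag}\\
\hat Q(l)_{ab}\neq0\quad\Longrightarrow\quad
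|\omega\cdot l+d_a-d_b|\leq M'\kappa\ .\label{range}
\end{gather}
\end{lemma}

\subsection{The almost reducibility theorem}

Given a large integer $N_0$, define
$$
M_j:=N_j^2\ ,\qquad N_{j+1}:=M_j^{2\sigma+1}=N_j^{4\sigma+2}\ .
$$
We write $O(N_j^{-\infty})$ for a sequence which is $O(N_j^{-r})$ for
every $r$.

\begin{theorem}\label{almost}
There are $N_0$ and $\epsilon_*>0$ such that the following holds for
$|\epsilon|<\epsilon_*$ and for every $\omega\in\Omega_\gamma$. There
are real numbers $\mu_a$ with $\sup_a|\mu_a-\lambda_a|<\infty$, and
unitary valued maps $U_j,Q_j\in\cO$, such that:
\begin{itemize}
\item[(a)] $|U_j|_{N_j}\leq N_j^{2n+2}$ and
$\sup_{a,\phi}\|((\cK-\mu_a)U_je_a)(\phi)\|_{L^2}=O(N_j^{-\infty})$;
\item[(b)] if $\hat Q_j(l)_{ab}\neq0$, then $|l|\leq N_{j+1}$ and
$|\omega\cdot l+\mu_a-\mu_b|\leq\zeta_j$, where
$\zeta_j=O(N_j^{-\infty})$ does not depend on $l,a,b$;
\item[(c)] $U_j=Y_jG_j$, where $G_j:=Q_0\cdots Q_{j-1}$ and the maps
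$Y_j^{\pm1}$ converge in all the norms $\|\cdot\|_{(r)}$.
\end{itemize}
\end{theorem}

\begin{proof}
{\it Choice of the constants.} The function
$$
\eta(N):=e^{-N/2}+\sum_{|\nu|>N}\big(\|V_\nu\|+\|W_\nu\|\big)
$$
decays faster than any power of $N$. Set
$$
\kappa_0:=c_1e\Big(1+\sum_\nu\|V_\nu\|\Big)\ ,\qquad c_2:=\kappa_0+1\ ,
\qquad\kappa_{j+1}^2:=N_{j+1}^{4n+5}\,\eta(N_j)\ .
$$
Since $N_{j+1}$ is a fixed power of $N_j$, for each $r$ one has
$\sup_{j\geq1}N_j^r\kappa_j\to0$ as $N_0\to\infty$. We take $N_0$ so
large that Lemma \ref{block} applies for $M\geq M_0$, that
$\eta(N_0)\leq1$, and that
\begin{equation}\label{small}
\kappa_j\leq N_{j+1}^{-\tau-1}\leq c_1^{-1}\quad(j\geq1)\ ,\qquad
\sum_{j\geq1}\kappa_j\leq1\ .
\end{equation}
Two more lower bounds on $N_0$, independent of $j$, appear below. We put
$\epsilon_*:=\eta(N_0)$ and approximate $P$ by
$$
P_0:=\Pi_{N_0}V\ ,\qquad P_j:=\Pi_{N_j}P\quad(j\geq1)\ .
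$$
For all $j\geq0$ one has $|P_{j+1}-P_j|_{N_{j+1}}\leq C\eta(N_j)$, with
$C$ depending only on $W$.

{\it Iteration.} We construct $U_j$, $D_j$ and $R_j=R_j^*$ such that
\begin{equation}\label{ind}
U_j^*(\cD_0+P_j)U_j=\cD_j+R_j\ ,\qquad
\|D_j-H_0\|\leq\sum_{i<j}\kappa_i\ ,\qquad
|R_j|_{N_j}\leq\kappa_j^2\quad\text{if }j\geq1\ .
\end{equation}
We start from $U_0:=1$ and $R_0:=P_0$. At every step, including $j=0$,
one has $c_1|R_j|_{N_j}\leq\kappa_j$. So Lemma \ref{normal}, with
$\kappa=\kappa_j$ and $N=N_j$, gives $X_j$ and $Z_j$ with
$|X_j|_{N_j}\leq1$ and $|Z_j|_{N_j}\leq\kappa_j$.

Next we apply Lemma \ref{block} to $\Pi_{M_j}Z_j$. For $j\geq1$ this is
allowed by \eqref{small}. For $j=0$ it is allowed because $R_0$ is
independent of $\phi$, and the proof of Lemma \ref{normal} shows that
then so is $Z_0$. We obtain $Q_j$ and $D_{j+1}$ with
$\|D_{j+1}-D_j\|\leq\kappa_j$. The identity in \eqref{ind} holds at step
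$j+1$ with
$$
U_{j+1}:=U_je^{X_j}Q_j\ ,\qquad
R_{j+1}:=Q_j^*(Z_j-\Pi_{M_j}Z_j)Q_j+U_{j+1}^*(P_{j+1}-P_j)U_{j+1}\ .
$$
Since $Q_j=\Pi_{N_{j+1}}Q_j$ is unitary, one has
$|Q_j|_{N_{j+1}}\leq e(3N_{j+1})^{n+1}$. As $N_{j+1}\geq N_j^6$, for
$N_0$ large an induction gives
\begin{equation}\label{growth}
|U_j|_{N_j}\ ,\ |G_j|_{N_j}\ \leq\
\prod_{i<j}\big(e\,|Q_i|_{N_{i+1}}\big)\leq N_j^{2n+2}\ .
\end{equation}
Moreover $|Z_j-\Pi_{M_j}Z_j|_{N_{j+1}}\leq e^{-N_j/2}\kappa_j$. Hence
$$
|R_{j+1}|_{N_{j+1}}\leq(c_2+C)N_{j+1}^{4n+4}\eta(N_j)\leq\kappa_{j+1}^2
$$
if $N_0\geq c_2+C$, and the induction is complete.

{\it Conclusions.} Since $\kappa_j=O(N_j^{-\infty})$, there is
$H_\infty=\diag(\mu_a)$ with $\|D_j-H_\infty\|=O(N_j^{-\infty})$. Item
(a) follows from \eqref{growth} and from
$$
(\cK-\mu_a)U_je_a=U_j(D_j-H_\infty+R_j)e_a+(P-P_j)U_je_a\ .
$$
Item (b) follows from \eqref{range}, with
$\zeta_j:=N_{j+1}\kappa_j+2\|D_j-H_\infty\|$.

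For (c), note that $Y_j:=U_jG_j^*$ satisfies
$Y_{j+1}=Y_j\exp(G_jX_jG_j^*)$. By \eqref{diag},
$$
[\cD_0,Q_i]=Q_i(D_{i+1}-H_0)-(D_i-H_0+\Pi_{M_i}Z_i)Q_i\ .
$$
The Leibniz rule and \eqref{growth} give
$|[\cD_0,G_j]|_{N_j}\leq3c_2jN_j^{2n+2}$. By \eqref{reg},
$\|G_j^{\pm1}\|_{(r)}$ is then bounded by a power of $N_j$. On the other
hand \eqref{reg}, \eqref{nf} and \eqref{ind} give
$\|X_j\|_{(r)}=O(N_j^{-\infty})$. Thus
$\sum_j\|G_jX_jG_j^*\|_{(r)}<\infty$ for every $r$, and the products
$Y_j^{\pm1}$ converge.
\end{proof}

\subsection{Melnikov conditions for the limiting eigenvalues}

We know nothing about the regularity of $\mu_a$ as a function of
$\omega$. We therefore compare it with the eigenvalues of a truncation
of $\cK$, which are Lipschitz.

\begin{lemma}\label{melnikov}
There is a set $\cE_\epsilon$ of Hausdorff dimension at most $n-1$ with
the following property. For every
$\omega\in\Omega_\gamma\setminus\cE_\epsilon$ and every integer $B\geq2$
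there are $\tau_1$ and $l_*$ such that
\begin{equation}\label{mel}
|\omega\cdot l+\mu_a-\mu_b|\geq|l|^{-\tau_1}\qquad\text{if }\
|l|\geq l_*\ \text{ and }\ \lambda_a,\lambda_b\leq|l|^B\ .
\end{equation}
\end{lemma}

\begin{proof}
Let $\pi_j$ be the projection of $L^2(\T^n\times\cM)$ on the Fourier
modes $|l|\leq M_j$, where $\T^n$ carries the normalized measure. On the
range of $\pi_j$, the operator $\cK_j:=\pi_j\cK\pi_j$ is selfadjoint,
bounded below and has compact resolvent. Let
$E^j_1(\omega)\leq E^j_2(\omega)\leq\dots$ be its eigenvalues. By the
min-max principle they are $M_j$-Lipschitz functions of
$\omega\in\R^n$.

For $\omega\in\Omega_\gamma$, the unit vector $\Psi:=U_je_a$ satisfies
$\|(1-\pi_j)\Psi\|\leq e^{-N_j}N_j^{2n+2}$ and
$$
(\cK_j-\mu_a)\pi_j\Psi=\pi_j(\cK-\mu_a)\Psi-\pi_jP(1-\pi_j)\Psi\ .
$$
By Theorem \ref{almost}(a) it follows that
\begin{equation}\label{quasi}
\sup_a\ \inf_i|\mu_a-E^j_i(\omega)|=O(N_j^{-\infty})\ .
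\end{equation}

Fix integers $B\geq2$ and $\tau_1\geq1$. For $|l|\geq4M_0$ define
$j=j(l)$ by $4M_j\leq|l|<4M_{j+1}$; then the error in \eqref{quasi}
decays faster than any power of $|l|$. By \eqref{weyl}, for
$\omega\in\Omega$ the operator $\cK_j$ has at most $C|l|^{n+B}$
eigenvalues below $|l|^B+c_2+1$. So, if $|l|$ is large and the inequality
in \eqref{mel} fails for some $\lambda_a,\lambda_b\leq|l|^B$, then
$\omega$ belongs to one of the sets
$$
\Sigma_{l,i,i'}:=\{\omega\in\Omega:|F(\omega)|\leq2|l|^{-\tau_1}\}\ ,
\quad F(\omega):=\omega\cdot l+E^j_i(\omega)-E^j_{i'}(\omega)\ ,\quad
i,i'\leq C|l|^{n+B}\ .
$$
Since $2M_j\leq|l|/2$, the function $F$ is $2|l|$-Lipschitz and
increases at rate at least $|l|/2$ in the direction of $l$. Hence the
part of $\Sigma_{l,i,i'}$ lying over a cube of side $|l|^{-\tau_1}$ in
$l^\perp$ has diameter at most $C|l|^{-\tau_1}$, and $\Sigma_{l,i,i'}$ is
covered by $C|l|^{(n-1)\tau_1}$ such parts.

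Let $\cE_{B,\tau_1}$ be the set of the points which belong to some
$\Sigma_{l,i,i'}$ for infinitely many $l$. The series
$\sum_l|l|^{2n+2B+(n-1-\alpha)\tau_1}$ converges for
$\alpha>n-1+(3n+2B)/\tau_1$, so this last number bounds the dimension of
$\cE_{B,\tau_1}$. The set
$\cE_\epsilon:=\bigcup_B\bigcap_{\tau_1}\cE_{B,\tau_1}$ has the required
properties.
\end{proof}

\subsection{Compactness and end of the proof of Theorem \ref{main}}

From now on $\omega\in\Omega_\gamma\setminus\cE_\epsilon$ is fixed, and
constants may depend on it.

\begin{lemma}\label{loc}
For every $\delta>0$ there is $C_\delta$ such that, for all $j$,
\begin{equation}\label{support}
\hat G_j(l)_{ab}\neq0\quad\Longrightarrow\quad
|l|\leq C_\delta\lambda_a^\delta\quad\text{and}\quad
|\omega\cdot l+\lambda_a-\lambda_b|\leq C\ .
\end{equation}
\end{lemma}

\begin{proof}
If $\hat G_j(l)_{ab}\neq0$, there are indices $a=a_0,a_1,\dots,a_j=b$
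and a decomposition $l=l_0+\dots+l_{j-1}$ such that
$\hat Q_i(l_i)_{a_ia_{i+1}}\neq0$ for all $i$. Put
$\bar\zeta_i:=\sum_{k\geq i}\zeta_k=O(N_i^{-\infty})$. By Theorem
\ref{almost}(b), $|l_i|\leq N_{i+1}$ and
\begin{equation}\label{path}
|\omega\cdot(l_i+\dots+l_{i'-1})+\mu_{a_i}-\mu_{a_{i'}}|\leq\bar\zeta_i\ ,
\qquad0\leq i<i'\leq j\ .
\end{equation}
The case $i=0$, $i'=j$ gives the second inequality in \eqref{support}.

Choose $B\geq2$ with $(4\sigma+2)/(B-1)\leq\delta$, and take
$\tau_1,l_*$ from Lemma \ref{melnikov}. Let $J_0$ be a large integer,
independent of $a,b,l,j$, such that $N_{J_0}\geq l_*$ and
\begin{equation}\label{J0}
\bar\zeta_i<N_{i+1}^{-\tau_1}\qquad\forall i\geq J_0\ .
\end{equation}
Let $J$ be the least integer $\geq J_0$ with $\lambda_a\leq N_J^{B-1}$.
By minimality $N_J\leq N_{J_0}+\lambda_a^\delta$, so it suffices to prove
$|l|\leq3N_J$. The terms $l_i$ with $i<J$ contribute at most
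$N_1+\dots+N_J\leq2N_J$. We may thus assume $j>J$, and we have to show
that
$$
k_i:=l_J+\dots+l_{i-1}\qquad(J\leq i\leq j)
$$
satisfies $|k_i|\leq N_J$. By \eqref{path} one has
$\lambda_{a_i}\leq N_J^{B-1}+C(N_J+|k_i|)$. If $J_0$ is large enough,
this gives
\begin{equation}\label{energy}
\lambda_{a_i}\leq x^B\qquad\text{whenever }\ x\geq N_J\ \text{ and }\
|k_i|\leq2x\ .
\end{equation}

We argue by induction, starting from $k_J=0$. Assume $|k_i|\leq N_J$.
If $|l_i|>N_J$, then by \eqref{energy} with $x=|l_i|$ we can apply
\eqref{mel} to $(l_i,a_i,a_{i+1})$. Together with \eqref{path} this gives
$\bar\zeta_i\geq N_{i+1}^{-\tau_1}$, against \eqref{J0}. So
$|l_i|\leq N_J$, and $|k_{i+1}|\leq2N_J\leq N_{J+1}$. If
$|k_{i+1}|>N_J$, we apply \eqref{mel} in the same way to
$(k_{i+1},a_J,a_{i+1})$ and get $\bar\zeta_J\geq N_{J+1}^{-\tau_1}$,
again against \eqref{J0}. Hence $|k_{i+1}|\leq N_J$.
\end{proof}

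\begin{proof}[End of the proof of Theorem \ref{main}]
With $\delta=1/2$, \eqref{support} implies
$C^{-1}\lambda_a\leq\lambda_b\leq C\lambda_a$. So, for each $a$, the
functions $G_je_a$ and $G_j^*e_a$ stay in a finite dimensional subspace
of $C^\infty(\T^n;\cH^2)$ which does not depend on $j$. By a diagonal
argument they all converge along a subsequence. Along it, $G_j(\phi)$
and $G_j(\phi)^*$ converge strongly for every $\phi$. The limit
$G(\phi)$ is therefore unitary, and it satisfies \eqref{support}.

Let $\Gamma_k$ be the spectral projection of $H_0$ on $[2^k,2^{k+1})$.
Then $\Gamma_{k'}G^{\pm1}\Gamma_k=0$ for $|k-k'|>C$, so $G(\phi)^{\pm1}$
is uniformly bounded on every $\cH^s$. Furthermore $G^{\pm1}\Gamma_k$ is
a trigonometric polynomial of degree at most $C_\delta2^{\delta k}$ and
of norm at most one. Bernstein's inequality gives
$$
\|\partial_\phi^\alpha G^{\pm1}\Gamma_k\|_{B(\cH^s;\cH^{s'})}
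\leq C\,2^{k(\delta|\alpha|-(s-s')/2)}\ .
$$
As $\delta$ is arbitrary, summing over $k$ we get
$G^{\pm1}\in C^\infty(\T^n;B(\cH^s;\cH^{s'}))$ for all $s>s'\geq0$.

Put $Y:=\lim Y_j$ and $U:=YG$. By Theorem \ref{almost}(c) and
interpolation, $Y^{\pm1}\in C^\infty(\T^n;B(\cH^s))$ for $0\leq s\leq2$.
Items 1--3 follow. Along our subsequence $U_je_a\to\Psi_a:=Ue_a$ in
$C^1(\T^n;\cH^2)$, so Theorem \ref{almost}(a) gives
$\cK\Psi_a=\mu_a\Psi_a$. This means that
$e^{-\im\mu_at}\Psi_a(\omega t)$ solves \eqref{schro}. Since the vectors
$\Psi_a(0)$ form an orthonormal basis, \eqref{floquet} follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The functions $e^{\im l\cdot\phi}\Psi_a$ form an orthonormal basis of
eigenfunctions of $\cK$, which proves item 1. The bound in item 2
follows from \eqref{floquet}. It shows that $\psi$ is a uniform limit in
$\cH^s$ of finite combinations of the quasiperiodic solutions
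$e^{-\im\mu_at}\Psi_a(\omega t)$, so $\psi$ is almost periodic.

For item 3, put $\xi:=U(0)^{-1}\psi(0)$ and
$$
\varphi(t):=Y(\omega t)^{-1}\psi(t)=G(\omega t)e^{-\im tH_\infty}\xi\ .
$$
This function is smooth and bounded with values in $L^2$. By
\eqref{support}, for $k$ large $\Gamma_k\varphi(t)$ is a finite sum of
terms $e^{-\im Et}v$ with $E\in[2^{k-1},2^{k+2}]$. Take a Schwartz
function $w$ such that $\int w(t)e^{-\im Et}dt$ equals $1$ for
$E\in[1/2,4]$ and vanishes near $E=0$. Then
$$
\Gamma_k\varphi(0)=\Gamma_k\int_\R w(t)\varphi(2^{-k}t)\,dt\ .
$$
All the moments of $w$ vanish, so by Taylor's formula at $t=0$ the
integral is $O(2^{-kr})$ for every $r$. Hence $\varphi(0)$, and with it
$\xi$, belongs to every $\cH^s$. By the regularity of $G$ and $Y$, all
the time derivatives of $\varphi$ and of $\psi$ are then bounded in
$L^2$, uniformly on $\R$. Elliptic regularity applied to
$H_0\partial_t^r\psi=\im\partial_t^{r+1}\psi-\partial_t^r(P\psi)$ shows,
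by induction on $k$, that they are all bounded in $H^{2k}(\cM)$.
\end{proof}

\section{Proof of the main lemmas}\label{proofs}

\begin{proof}[Proof of Lemma \ref{normal}]
Let $f(x)=\int\check f(t)e^{\im tx}dt$ with $\check f\in L^1(\R)$. For
$A\in\cB_N$ define $T_fA$ by
$$
(T_fA)_\nu:=\int_\R\check f(t)\,e^{\im t\omega\cdot l/\kappa}\,
e^{\im tD/\kappa}A_\nu\,e^{-\im tD/\kappa}\,dt\ .
$$
The map $T_f$ multiplies $\hat A(l)_{ab}$ by
$f((\omega\cdot l+d_a-d_b)/\kappa)$, and
$|T_fA|_N\leq\|\check f\|_{L^1}|A|_N$.

Fix a real even function $f_1\in C_c^\infty(-1,1)$ equal to $1$ near
$0$, and put $f_2(x):=(f_1(x)-1)/x$. Both functions belong to $H^1(\R)$,
so $\check f_1,\check f_2\in L^1$. Given $S=S^*\in\cB_N$, define
$$
Z:=T_{f_1}S\ ,\qquad X:=\kappa^{-1}T_{f_2}S\ .
$$
Then $Z=Z^*$ satisfies \eqref{res}, $X=-X^*$ because $f_2$ is real and
odd, and the homological equation $[\cD,X]=Z-S$ holds. Moreover
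\begin{equation}\label{linear}
\kappa|X|_N+|[\cD,X]|_N+|Z|_N\leq C|S|_N
\end{equation}
with an absolute constant. From
$\frac d{ds}e^{-sX}\cD e^{sX}=e^{-sX}[\cD,X]e^{sX}$ we get
$$
e^{-X}(\cD+R)e^X=\cD+Z-S+\Phi(S)\ ,
$$
where
$$
\Phi(S):=e^{-X}Re^X+\int_0^1\big(e^{-sX}(Z-S)e^{sX}-(Z-S)\big)ds\ .
$$
It remains to solve $S=\Phi(S)$. The map $\Phi$ preserves
selfadjointness and $\Phi(0)=R$. Since $X$ and $Z$ are linear in $S$,
\eqref{linear} shows that on the ball $|S|_N\leq2|R|_N$ the Lipschitz
constant of $\Phi$ is at most $C|R|_N/\kappa\leq C/c_1$. For $c_1$ large
this is less than $1/2$, so $\Phi$ has a fixed point in the ball, and
\eqref{nf} follows from \eqref{linear}. If $R$ is independent of $\phi$,
so are the iterates $\Phi^k(0)$, and hence $X$ and $Z$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{block}]
Consider the graph on $\Z^n\times\cA$ in which $(l,a)$ and $(l',b)$ are
joined when $\hat Z(l-l')_{ab}\neq0$. Along an edge, the vector
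$(l,m_a)$ changes by at most $M$ and the number $\omega\cdot l+d_a$ by
at most $\kappa$. Hence $\lambda_a$ changes by at most
$3c_2+|\omega|M\leq M^2$. By Lemma \ref{sep}, the projection on $\cA$ of
a connected component has at most $T:=M^{2\sigma}$ elements.

We claim that this projection is injective on each component. If $Z$ is
independent of $\phi$, this is clear because $l$ is constant on
components. In the other case, suppose the claim false and take a
shortest path joining two distinct points of the form $(l,a)$ and
$(l',a)$. Its vertices, except the last one, have distinct projections,
so it has at most $T$ edges. Therefore $0<|l-l'|\leq TM=M'$ and
$$
|\omega\cdot(l-l')|\leq T\kappa\leq M^{-1}(M')^{-\tau}\ .
$$
For $M>1/\gamma$ this contradicts $\omega\in\Omega_\gamma$.

The graph is invariant under translations in $l$, so the projections of
the components form a partition of $\cA$. For each class $\cC$ of this
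partition, choose one component $\{(l_a,a):a\in\cC\}$ above it. Then $Z$
is block diagonal, and on the block $\cC$ one has
$$
Z(\phi)=E(\phi)Z(0)E(\phi)^*\ ,\qquad
E(\phi):=\diag(e^{\im l_a\cdot\phi})\ .
$$
It follows that on this block
$$
E^*(\cD+Z)E=-\im\omega\cdot\partial_\phi+\diag(d_a+\omega\cdot l_a)+Z(0)\ .
$$
By Weyl's inequality for Hermitian matrices, there is a constant unitary
matrix $O$ such that
$$
O^*\big(\diag(d_a+\omega\cdot l_a)+Z(0)\big)O
=\diag(d'_a+\omega\cdot l_a)\ ,\qquad|d_a'-d_a|\leq\|Z(0)\|\ .
$$
Defining $Q:=EOE^*$ on each block, we obtain \eqref{diag}. An entry
$\hat Q(l)_{ab}$ can be nonzero only if $a$ and $b$ are in the same
class and $l=l_a-l_b$. The points $(l_a,a)$ and $(l_b,b)$ are joined by
fewer than $T$ edges, which gives $Q=\Pi_{M'}Q$ and \eqref{range}.
Finally $[\cD,Q]=Q(D'-D)-ZQ$ belongs to every $\cB_N$, so $Q\in\cO$.
\end{proof}

\subsection{Separation of the eigenvalues}

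We now prove Lemma \ref{sep}. Put $\rho_a:=\sqrt{\lambda_a-1}$, and set
$\beta:=0$ in the case of the disk. In this subsection $K$ is a large
integer, constants depend only on $\cM$, and
$$
T:=K^{\beta+4}\ ,\qquad\Lambda:=TK\ .
$$
We will show that there is no $K$-connected set $\cS$ such that
\begin{equation}\label{absurd}
\#\cS=T\ ,\qquad\rho:=\max_{a\in\cS}\rho_a\geq\Lambda^4\ .
\end{equation}
For such a set, the smallest interval $I$ containing the numbers $m_a$,
$a\in\cS$, has length at most $\Lambda$, and
\begin{equation}\label{close}
|\rho_a-\rho|\leq\Lambda/\rho\leq\Lambda^{-3}\qquad\forall a\in\cS\ .
\end{equation}

\begin{lemma}\label{curve}
If $\cS$ is $K$-connected and satisfies \eqref{absurd}, then the numbers
$m_a$, $a\in\cS$, are distinct, and there is $f\in C^2(I)$ such that
\begin{equation}\label{f}
\dist(f(m_a),\Z)\leq\frac{C\Lambda}\rho\quad\forall a\in\cS\ ,\qquad
\frac1{CK^\beta\rho}\leq|f''|\leq\frac{CK}\rho\quad\text{on }I\ .
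\end{equation}
\end{lemma}

\begin{proof}[Proof in the case of the disk]
Here $a=(m,k)$ and $\rho_a=j_{|m|,k}>|m|$ is the $k$-th positive zero of
the Bessel function $J_m$. The function $y=\sqrt xJ_m(x)$ solves
\begin{equation}\label{sturm}
y''+\Big(1-\frac{m^2-1/4}{x^2}\Big)y=0\ .
\end{equation}
By Sturm comparison its positive zeros are more than $2$ apart. So, by
\eqref{close}, the $m_a$ are distinct.

Consider the smallest rectangle, with sides parallel to the axes,
containing the points $(x,z)=(\rho_a,m_a)$, $a\in\cS$. On it the
function $1-z^2/x^2$ varies by $O(\Lambda^{-3})$. We claim that
\begin{equation}\label{glance}
1-z^2/x^2\geq K^{-2}/4\qquad\text{on this rectangle.}
\end{equation}
Otherwise $1-z^2/x^2\leq K^{-2}/2$ on the whole rectangle. In particular
all the $m_a$ have the same sign, say positive, and $m_a\geq\rho_a/2$.
Take two $K$-adjacent elements $a=(m,k)$ and $b=(m',k')$ of $\cS$, with
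$m<m'\leq m+K$. The numbers $j_{m,i}^2$ are the min-max values of the
form $\int_0^1(|v'|^2+m^2r^{-2}|v|^2)\,r\,dr$, whose domain does not
depend on $m\geq1$. Hence
$$
j_{m,i}^2+m'^2-m^2\leq j_{m',i}^2\leq(m'/m)^2j_{m,i}^2\qquad\forall i\ .
$$
If $k'\geq k$, the first inequality gives $\lambda_b-\lambda_a>m>K$,
which is impossible. Suppose $k'<k$. For $x\leq\rho_a$ the coefficient in
\eqref{sturm} is at most $K^{-2}$, so $j_{m,k-1}\leq\rho_a-\pi K$. The
second inequality then gives
$$
\rho_b\leq(1+K/m)\,j_{m,k-1}\leq\rho_a-\pi K+2K\ ,
$$
against \eqref{close}. This proves \eqref{glance}.

Let $\Theta$ be the function defined in \eqref{Theta} and put
$f(z):=\Theta(\rho,z)/\pi+1/4$. One has $0<\partial_x\Theta\leq1$ and
$\partial_z^2\Theta=(x^2-z^2)^{-1/2}$. The bounds on $f''$ follow from
\eqref{glance}. Lemma \ref{bessel}, together with \eqref{close} and
\eqref{glance}, gives $\dist(f(m_a),\Z)\leq CK^5/\rho=C\Lambda/\rho$.
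\end{proof}

\begin{proof}[Proof in the case of a surface of revolution]
We use a theorem of Colin de Verdi\`ere \cite[Th.~6.1]{CdV80} (see also
\cite[Sect.~2]{Zel98}). For the metrics \eqref{metric}, the joint
eigenfunctions of $\Delta$ and $L$ can be labelled by the integer pairs
$a=(m_a,k_a)$, $|m_a|\leq k_a$, in such a way that
$$
\rho_a^2=F_2(m_a,k_a+\tfrac12)+O(1)\ .
$$
Here $F_2$ is the Hamiltonian $|\xi|^2$ written in action variables: it
is homogeneous of degree two and $F_2(c,g(c))=1$ for $|c|\leq1$. Thus
$\tilde\rho_a:=F_2(m_a,k_a+\frac12)^{1/2}$ satisfies
$$
|m_a|\leq\tilde\rho_a\ ,\qquad
k_a+\tfrac12=\tilde\rho_a\,g(m_a/\tilde\rho_a)\ ,\qquad
\tilde\rho_a=\rho+O(\Lambda/\rho)\qquad\forall a\in\cS\ .
$$
Extend $g$ smoothly to $\R$ and put $f(z):=\rho\,g(z/\rho)-1/2$. Then
$k_a=f(m_a)+O(\Lambda/\rho)$. This is the first part of \eqref{f}. It
also shows that $m_a$ determines $k_a$, so the $m_a$ are distinct. The
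upper bound on $f''$ is obvious.

For the lower bound, take two distinct $K$-adjacent elements
$a,b\in\cS$. The fraction $p/q:=(k_a-k_b)/(m_a-m_b)$ has denominator
$q\leq K$. For $z\in I$, the point $z/\rho$ is within $O(\Lambda^{-3})$
of $c:=m_a/\tilde\rho_a\in[-1,1]$. By the mean value theorem
$g'(c)=p/q+O(\Lambda^{-3})$. Then \eqref{twist} gives
$|g''(z/\rho)|\geq c_0K^{-\beta}/2$ on $I$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{sep}]
Suppose that a $K$-connected set satisfies \eqref{absurd}. Let
$z_1<z_2<z_3$ be the smallest, a median and the largest of the numbers
$m_a$. The integers $p_1:=z_2-z_1$ and $p_2:=z_3-z_2$ satisfy
$p_1,p_2\geq T/3$ and $p_1+p_2\leq\Lambda$. For some $z\in I$,
$$
A:=p_2f(z_1)-(p_1+p_2)f(z_2)+p_1f(z_3)
=\tfrac12\,p_1p_2(p_1+p_2)f''(z)\ .
$$
By \eqref{f}, $|A|\leq CK\Lambda^3/\rho\leq C/T<1/2$. Hence
$$
|A|=\dist(A,\Z)\leq C(p_1+p_2)\Lambda/\rho\ .
$$
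The lower bound on $|f''|$ now gives $p_1p_2\leq CK^\beta\Lambda$, and
so $T\leq CK^{\beta+1}$. This is false for large $K$.

In a $K$-connected set with at least $T$ elements, each element belongs
to a $K$-connected subset with exactly $T$ elements. Such a set is
therefore contained in $\{a:\rho_a<\Lambda^4\}$, and by \eqref{weyl} it
has at most $C\Lambda^8$ elements. This proves the lemma for large
integers $K$. A $K$-connected set is also $K'$-connected for $K'\geq K$,
so enlarging $\sigma$ we cover all $K\geq2$.
\end{proof}

\appendix

\section{Some technical lemmas}

For $x>|z|$ define
\begin{equation}\label{Theta}
\Theta(x,z):=\sqrt{x^2-z^2}-z\arccos(z/x)\ .
\end{equation}
The next lemma is a form of the classical Debye approximation. We
include a proof because we need uniformity in the order.

\begin{lemma}\label{bessel}
If $m\in\Z$, $\rho>|m|$ and $J_m(\rho)=0$, then
$$
\dist\Big(\frac{\Theta(\rho,m)}\pi+\frac14\,,\Z\Big)\leq
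\frac1\rho\Big(1-\frac{m^2}{\rho^2}\Big)^{-5/2}\ .
$$
\end{lemma}

\begin{proof}
Put $w:=\sqrt{x^2-m^2}$, and take $\zeta:=\Theta(x,m)$ as independent
variable, so that $d\zeta=w\,dx/x$. Bessel's equation
$(x\partial_x)^2J_m+w^2J_m=0$ becomes, for $y:=w^{1/2}J_m$,
$$
y_{\zeta\zeta}+(1+q)y=0\ ,\qquad
q:=\frac{5x^4}{4w^6}-\frac{x^2}{w^4}>0\ .
$$
Write $y=r\cos\alpha$ and $y_\zeta=-r\sin\alpha$. Then
$\alpha_\zeta=1+q\cos^2\alpha$. Between two zeros of $y$ the angle
$\alpha$ changes by a multiple of $\pi$. So, if $\rho'>\rho$ is another
zero of $J_m$, the distance of $\Theta(\rho',m)-\Theta(\rho,m)$ from
$\pi\Z$ is at most
$$
\int_\rho^\infty q\,\frac wx\,dx\leq
\frac54\int_\rho^\infty\frac{x^3}{w^5}\,dx\leq
\frac5{4\rho}\Big(1-\frac{m^2}{\rho^2}\Big)^{-5/2}\ .
$$
Let $\rho'\to\infty$ with $m$ fixed. One has
$\Theta(x,m)=x-m\pi/2+o(1)$ and
$\sqrt{\pi x/2}\,J_m(x)=\cos(x-m\pi/2-\pi/4)+o(1)$. Hence the distance
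of $\Theta(\rho',m)+\pi/4$ from $\pi\Z$ tends to zero, and the result
follows.
\end{proof}

\begin{lemma}\label{generic}
The function $g$ defined in \eqref{action} is smooth on $[-1,1]$. For a
nonspherical ellipsoid of revolution, $g''$ has no zeros. For any $h$ as
in \eqref{metric} and for almost every $t\geq0$, the surface defined by
$h(z)+t(1-z^2)$ is Diophantine, with $\beta=12$.
\end{lemma}

\begin{proof}
For $0<c<1$, differentiate \eqref{action} and substitute
$z=\cos u=\sqrt{1-c^2}\cos v$. Since $\int_0^\pi(1-z^2)^{-1}dv=\pi/c$,
one gets
\begin{equation}\label{rot}
g'(c)=\frac c\pi\int_0^\pi\frac{1-h(z)}{1-z^2}\,dv\ .
\end{equation}
The integrand is a smooth function of $z\in[-1,1]$. Only its even part
contributes, and this is a smooth function of $z^2$. As $g$ is even and
continuous, \eqref{rot} holds on $[-1,1]$ and $g$ is smooth.

For the ellipsoid with semiaxes $1,1,\ell$ one has
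$h^2=z^2+\ell^2(1-z^2)$, and \eqref{rot} gives
$$
g''(c)=\frac{1-\ell^2}\pi\int_0^\pi\partial_c\Big(\frac c{1+h}\Big)dv
=\frac{1-\ell^2}\pi\int_0^\pi
\frac{h+\cos^2v+\ell^2\sin^2v}{h(1+h)^2}\,dv\ ,
$$
which is nonzero if $\ell\neq1$.

By \eqref{rot}, adding $t(1-z^2)$ to $h$ changes $g'(c)$ into
$g'(c)-tc$. Let $t$ vary in a bounded interval, fix $c_0\in(0,1)$ and
integers $p$ and $q\geq1$, and put
$$
F_t(c):=g'(c)-tc-p/q\ ,\qquad\eta:=c_0q^{-12}\ .
$$
Suppose that $|F_t(c)|+|F_t'(c)|<\eta$ for some $c\in[-1,1]$; this
requires $|p|\leq Cq$. Choose $c'\in\eta^{1/2}\Z\cap[-1,1]$ with
$|c-c'|\leq\eta^{1/2}$. By Taylor's formula $|F_t(c')|\leq C\eta$. If
$|c'|\geq\eta^{1/4}$, this confines $t$ to an interval of length
$C\eta^{3/4}$, and there are at most $C\eta^{-1/2}$ choices of $c'$. If
$|c'|<\eta^{1/4}$, then $|F_t'(c)|<\eta$ gives
$|t-g''(0)|\leq C\eta^{1/4}$. So these values of $t$ have measure at most
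$C\eta^{1/4}$. Summing over $p$ and $q$, we find that \eqref{twist} fails
on a set of measure at most $Cc_0^{1/4}\sum_qq^{-2}$, which tends to
zero with $c_0$.
\end{proof}

\begin{thebibliography}{FGN20}
\small

\bibitem[Bam17]{Bam17} D.~Bambusi, \emph{Reducibility of 1-d
Schr\"odinger equation with time quasiperiodic unbounded perturbations,
II}, Comm. Math. Phys. 353 (2017), 353--378.

\bibitem[BG01]{BG01} D.~Bambusi, S.~Graffi, \emph{Time quasi-periodic
unbounded perturbations of Schr\"odinger operators and KAM methods},
Comm. Math. Phys. 219 (2001), 465--480.

\bibitem[BL22]{BL22} D.~Bambusi, B.~Langella, \emph{Growth of Sobolev
norms in quasi integrable quantum systems}, arXiv:2202.04505.

\bibitem[BB13]{BB13} M.~Berti, P.~Bolle, \emph{Quasi-periodic solutions
with Sobolev regularity of NLS on $\T^d$ with a multiplicative
potential}, J. Eur. Math. Soc. 15 (2013), 229--286.

\bibitem[Ble94]{Ble94} P.~M.~Bleher, \emph{Distribution of energy levels
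of a quantum free particle on a surface of revolution}, Duke Math. J. 74
(1994), 45--93.

\bibitem[Bou98]{Bou98} J.~Bourgain, \emph{Quasi-periodic solutions of
Hamiltonian perturbations of 2D linear Schr\"odinger equations}, Ann. of
Math. 148 (1998), 363--439.

\bibitem[CdV80]{CdV80} Y.~Colin de Verdi\`ere, \emph{Spectre conjoint
d'op\'erateurs pseudo-diff\'erentiels qui commutent. II. Le cas
int\'egrable}, Math. Z. 171 (1980), 51--73.

\bibitem[CHP15]{CHP15} L.~Corsi, E.~Haus, M.~Procesi, \emph{A KAM result
on compact Lie groups}, arXiv:1411.0293.

\bibitem[Don26]{Don26} Y.~Dong, \emph{Quasi-periodic response solutions
for the cubic Klein--Gordon equation on the disk}, arXiv:2612.34163.

\bibitem[Eli92]{Eli92} L.~H.~Eliasson, \emph{Floquet solutions for the
1-dimensional quasi-periodic Schr\"odinger equation}, Comm. Math. Phys.
146 (1992), 447--482.

\bibitem[Eli97]{Eli97} L.~H.~Eliasson, \emph{Discrete one-dimensional
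quasi-periodic Schr\"odinger operators with pure point spectrum}, Acta
Math. 179 (1997), 153--196.

\bibitem[EK09]{EK09} L.~H.~Eliasson, S.~B.~Kuksin, \emph{On reducibility
of Schr\"odinger equations with quasiperiodic in time potentials}, Comm.
Math. Phys. 286 (2009), 125--135.

\bibitem[FG19]{FG19} R.~Feola, B.~Gr\'ebert, \emph{Reducibility of
Schr\"odinger equation on the sphere}, arXiv:1905.11964.

\bibitem[FGN20]{FGN20} R.~Feola, B.~Gr\'ebert, T.~Nguyen,
\emph{Reducibility of Schr\"odinger equation on a Zoll manifold with
unbounded potential}, arXiv:1910.10657.

\bibitem[GP19]{GP19} B.~Gr\'ebert, E.~Paturel, \emph{On reducibility of
quantum harmonic oscillator on $\R^d$ with quasiperiodic in time
potential}, Ann. Fac. Sci. Toulouse Math. 28 (2019), 977--1014.

\bibitem[HW05]{HW05} M.~B.~Hastings, X.-G.~Wen, \emph{Quasiadiabatic
continuation of quantum states: the stability of topological
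ground-state degeneracy and emergent gauge invariance}, Phys. Rev. B 72
(2005), 045141.

\bibitem[HY12]{HY12} X.~Hou, J.~You, \emph{Almost reducibility and
non-perturbative reducibility of quasi-periodic linear systems}, Invent.
Math. 190 (2012), 209--260.

\bibitem[Kri99]{Kri99} R.~Krikorian, \emph{R\'eductibilit\'e presque
partout des flots fibr\'es quasi-p\'eriodiques \`a valeurs dans des
groupes compacts}, Ann. Sci. \'Ecole Norm. Sup. 32 (1999), 187--240.

\bibitem[Zel98]{Zel98} S.~Zelditch, \emph{The inverse spectral problem
for surfaces of revolution}, J. Differential Geom. 49 (1998), 207--264;
numbering as in arXiv:math-ph/0002012.

\end{thebibliography}

\end{document}
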